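\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=2.8cm,a4paper]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Partial regularity for supercritical NLS]{Partial regularity of solutions to the energy supercritical nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a partial regularity theorem for the 3D defocusing equation $i\partial_tu+\Delta u=|u|^pu$ in the energy-supercritical range $p>4$. It applies to the global weak solutions obtained by truncating the nonlinearity, with arbitrarily large finite energy data in $L^1$. Outside a compact set of times of Hausdorff dimension less than one, these solutions are bounded and continuous strong solutions. This holds without symmetry for $4<p<5.238\ldots$. For radial data it holds for every $p>4$, and the dimension is at most $1-2/p$. As a consequence, the solutions decay like $|t|^{-3/2}$ and scatter, whether or not they form singularities on the way.
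\end{abstract}

\maketitle

\section{Introduction}

We study the defocusing equation
\begin{equation}\label{eq:NLS}
\begin{cases}
i\partial_t u+\Delta u=|u|^{p}u,\quad (t,x)\in\R\times\R^3,\\
u(0,x)=u_0(x).
\end{cases}
\end{equation}
The free evolution turns integrable data into bounded functions:
\begin{equation}\label{eq:disp}
\norm{e^{it\Delta}u_0}_{L^\infty}\le C|t|^{-3/2}\norm{u_0}_{L^1}.
\end{equation}
For $p=4$ the nonlinear flow obeys a bound of the same kind. This was shown by Fan and Zhao \cite{FZ} for regular data, by Guo, Huang and Song \cite{GHS} with a direct argument for data in $L^1\cap H^3$, and by Kowalski \cite{Kow} for data in $L^1\cap\dot H^1$. All three proofs start from the global spacetime bound of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. We ask how much of \eqref{eq:disp} survives when $p>4$, where no such bound is available.

The scaling $u(t,x)\to\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves \eqref{eq:NLS} and the norm of $\dot H^{s_c}$, where $s_c=\frac32-\frac2p$. If $p>4$ then $s_c>1$, so the energy
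\[
E(u)=\int\frac12|\nabla u|^2+\frac1{p+2}|u|^{p+2}\,dx
\]
is supercritical. Large data results for supercritical equations have mostly assumed an a priori bound in $\dot H^{s_c}$ (Killip--Visan \cite{KV} in high dimensions, Murphy \cite{Mur} and Bulut \cite{Bul} for radial data in 3D). Others treat data of a special form \cite{BDSW}, or a nonlinearity that is supercritical only by a double logarithm \cite{Roy}. Global regularity cannot be expected in general. For certain powers, finite time blow-up from smooth data was found by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} in dimensions five and higher. A recent preprint of Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} reaches dimension three.

On the other hand, global weak solutions exist for every $p$, by a classical compactness argument (see \cite{Caz}). We fix the construction. Call $g\in C^1([0,\infty))$ \emph{admissible} if
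\begin{equation}\label{eq:adm}
0\le g(h)\le h^p,\qquad 2g(h)\le hg'(h)\le p\,g(h),\qquad \sup_{h>0}h^{-2}g(h)<\infty .
\end{equation}
Let $g_n$ be admissible with $g_n(h)\to h^p$ locally uniformly, for example $g_n(h)=h^p(1+h^2/n^2)^{1-p/2}$. Let $u_{0,n}\to u_0$ be standard radial mollifications of $u_0\in H^1\cap L^{p+2}$. The subcritical problem
\begin{equation}\label{eq:NLSn}
i\partial_tu_n+\Delta u_n=g_n(|u_n|)u_n,\qquad u_n(0)=u_{0,n},
\end{equation}
has a global solution. We call $u$ a \emph{limit solution} of \eqref{eq:NLS} if, along a subsequence, $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t\in\R$. Limit solutions exist and solve \eqref{eq:NLS} in the sense of distributions. The set of \emph{singular times} of $u$ is the closed set
\[
\Sigma=\{t\in\R:\ u\notin L^\infty(I\times\R^3)\text{ for every open interval }I\ni t\}.
\]

For the Navier--Stokes equations, Leray \cite{Ler} proved that the singular times of his weak solutions form a compact null set. Scheffer \cite{Sch} showed that its Hausdorff dimension is at most $1/2$; see \cite{CKN} for the theory in spacetime. These results rest on dissipation, which \eqref{eq:NLS} lacks. To our knowledge no bound on the size of $\Sigma$ of this type was known for any $p>4$, even for radial Schwartz data. We prove the following.

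\begin{thm}\label{Th1}
Let $p>4$ and $u_0\in H^1(\R^3)\cap L^{p+2}(\R^3)\cap L^1(\R^3)$, and let $u$ be any limit solution of \eqref{eq:NLS}.

(1) If $p<p_*:=\frac{37+\sqrt{1729}}{15}=5.238\ldots$, then
\begin{equation}\label{eq:dim1}
\dim_H\Sigma\le\gamma_p:=\frac32-\frac{37}{15p}-\frac4{5p^2}<1 .
\end{equation}

(2) If $u_0$ is radial, then for every $p>4$
\begin{equation}\label{eq:dim2}
\dim_H\Sigma\le1-\frac2p ,
\end{equation}
and $u$ is continuous on $\{x\ne0\}$.

In both cases, on each component $I$ of $\R\setminus(\Sigma\cup\{0\})$ the solution is continuous in $(t,x)$, belongs to $C(I;H^1)$ and has constant energy. Moreover $\Sigma$ is compact, and there are $\phi_\pm\in H^1$ and $C,T_*>0$ such that $\norm{u(t)-e^{it\Delta}\phi_\pm}_{H^1}\to0$ as $t\to\pm\infty$ and
\begin{equation}\label{eq:decay}
\norm{u(t)}_{L^\infty}\le C|t|^{-3/2},\qquad
\norm{u(t)-e^{it\Delta}\phi_\pm}_{L^\infty}\le C|t|^{-3(p-1)/2},\qquad \pm t\ge T_* .
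\end{equation}
\end{thm}

The heart of the theorem is \eqref{eq:dim1} and \eqref{eq:dim2}. The statements about large times follow from the same regularity criterion. Boundedness is a natural notion of regularity here, because bounded $H^1$ solutions are determined by their value at one time. The number $1-\frac2p=s_c-\frac12$ is the one dictated by the scaling of the Morawetz inequality, as $\frac12$ is dictated by the energy inequality for Navier--Stokes. The number $\gamma_p$ tends to $\frac56$ as $p\to4$. We do not know whether these bounds are sharp, whether limit solutions are unique beyond a singular time, or whether (1) has a counterpart for $p\ge p_*$.

The proof has two ingredients. The first is a quantity $L(t)$ that is integrable in time and stronger than the energy. It plays the role of Leray's dissipation. For radial data it comes from the Morawetz inequality of Lin and Strauss \cite{LS}. For general data we use $\int|u|^{p+8/3}dx$. The bound on this quantity is the analogue of Serre's estimate for gas dynamics \cite{Serre}, and we follow his use of the periodic Monge--Amp\`ere equation. His theorem does not apply directly, since the stress tensor of \eqref{eq:NLS} is not positive, so we include a complete proof.

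The second ingredient replaces parabolic smoothing. Nothing forces $u$ back into $\dot H^{s_c}$ after a singularity. But $|u|^pu$ stays bounded in $L^1$, so by \eqref{eq:disp} a singularity contributes only a bounded function at later times. Bourgain \cite{Bou} and Tao \cite{Tao} treated the distant past in a similar way for the energy-critical equation. We show that the recent past is also harmless at any time near which $L$ does not concentrate. The solution can then be restarted from that time in spaces that are not based on $L^2$, in the manner of Cazenave and Weissler \cite{CW}. To reach all powers in the radial case, we first bound the solution outside a parabola by solving a one-dimensional Neumann problem from a well-chosen radius.

\section{Proof of the main Theorem}

We write $X\les Y$ for $X\le CY$, and $\norm{\cdot}_q$ for the norm of $L^q(\R^3)$. Sums over $\tau$ or $R$ run over powers of two. We often use
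\begin{equation}\label{eq:sum}
\sum_\tau(t+\tau)^{-\theta}\tau^{\theta-\kappa}\les t^{-\kappa},\qquad t>0,\quad 0<\kappa<\theta .
\end{equation}
For $0<\sigma<1$, the Besov space $B^\sigma_q:=B^\sigma_{q,\infty}(\R^3)$ carries the norm
\[
\norm f_{B^\sigma_q}=\norm f_q+\sup_{0<|y|\le1}|y|^{-\sigma}\norm{f(\cdot+y)-f}_q .
\]
We recall from \cite{Tri} that
\begin{equation}\label{eq:emb}
B^\sigma_q\subset L^m\qquad\text{if } q\le m<\infty\ \text{ and }\ \sigma>\frac3q-\frac3m .
\end{equation}
For $2<q<\infty$, H\"older's inequality and the $L^{q'}\to L^q$ dispersive estimate give
\begin{equation}\label{eq:besov}
\norm f_{B^{2/q}_q}\les\norm f_{H^1}+\norm f_\infty,\qquad
\norm{e^{it\Delta}f}_{B^\sigma_q}\les|t|^{-3(\frac12-\frac1q)}\norm f_{B^\sigma_{q'}} .
\end{equation}

Let $g$ be admissible, or let $g(h)=h^p$. Put $F(z)=g(|z|)z$ and $G(z)=\int_0^{|z|}g(h)h\,dh$. The function $g(h)/h^2$ is nondecreasing and $g(h)/h^p$ is nonincreasing. Hence
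\begin{equation}\label{eq:FG}
|DF(z)|\le(p+1)g(|z|),\qquad \frac{g(|z|)|z|^2}{p+2}\le G(z)\le\frac{g(|z|)|z|^2}4 .
\end{equation}
For radial functions we write $r=|x|$ and $f_r=\partial_rf$. Besides \eqref{eq:disp}, we need two bounds in $L^\infty$ that are integrable at $t=0$.

\begin{lem}\label{lem:lin}
Let $f\in H^1(\R^3)$. If $3p<m<6p$, then
\begin{equation}\label{eq:lin1}
\norm{e^{it\Delta}F(f)}_\infty\les|t|^{-3p/m}\norm f_m^p\norm f_{H^1}.
\end{equation}
If $f$ is radial, then
\begin{equation}\label{eq:lin2}
\norm{e^{it\Delta}f}_\infty\les|t|^{-1/2}N(f),\qquad N(f):=\int_0^\infty r|f_r|\,dr .
\end{equation}
\end{lem}

\begin{proof}
Let $\frac1q=\frac12-\frac pm$. Then $q>3$, so $W^{1,q}\subset L^\infty$. Since $\norm{F(f)}_{W^{1,q'}}\les\norm f_m^p\norm f_{H^1}$, the dispersive estimate gives \eqref{eq:lin1}.

For \eqref{eq:lin2}, let $\psi$ be the odd extension of $rf(r)$ to $\R$. Then $r\,e^{it\Delta}f=e^{it\partial_r^2}\psi$, and the right side vanishes at $r=0$. Therefore
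\[
\norm{e^{it\Delta}f}_\infty\le\norm{e^{it\partial_r^2}\psi'}_{L^\infty(\R)}\les|t|^{-1/2}\int_0^\infty\big(|f|+r|f_r|\big)\,dr ,
\]
and $\int_0^\infty|f|\,dr\le N(f)$.
\end{proof}

We next describe the approximate solutions. If $g$ is admissible and $u(0)\in H^2$, then
\begin{equation}\label{eq:NLSg}
i\partial_tu+\Delta u=F(u)
\end{equation}
has a unique solution $u\in C(\R;H^2)\cap C^1(\R;L^2)$. It conserves $\norm u_2$ and $\int\frac12|\nabla u|^2+G(u)\,dx$, and it is radial if $u(0)$ is; see \cite{Kato,Caz}.

\emph{Until Subsection \ref{sub:proof}, $u$ denotes such a solution, with}
\[
\norm{u(0)}_{H^1}+\norm{u(0)}_{p+2}+\norm{u(0)}_1\le A .
\]
\emph{Constants may depend on $p$, on $A$, and on the parameters $\gamma$ and $B$ below. They never depend on $g$ or on the $H^2$ norm of $u$.}

The conservation laws and \eqref{eq:FG} give
\begin{equation}\label{eq:energy}
\norm{u(t)}_{H^1}+\int g(|u(t)|)|u(t)|^2dx+\norm{F(u(t))}_1\les1,\qquad t\in\R,
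\end{equation}
where we used $|F(u)|\le|u|^2+g(|u|)|u|^2$. Put $U_a(t)=e^{i(t-a)\Delta}u(a)$, so that
\begin{equation}\label{eq:duhamel}
u(t)=U_a(t)-i\int_a^te^{i(t-t')\Delta}F(u(t'))\,dt' .
\end{equation}
Since $U_a(t)=e^{it\Delta}u(0)-i\int_0^ae^{i(t-t')\Delta}F(u(t'))dt'$, the bounds \eqref{eq:disp} and \eqref{eq:energy} yield
\begin{equation}\label{eq:past}
\norm{U_a(t)}_\infty\les t^{-3/2}+(t-a)^{-1/2},\qquad\norm{U_a(t)}_{H^1}\les1,\qquad 0\le a<t .
\end{equation}

Define
\[
\rho=|u|^2,\quad J=2\im(\bar u\nabla u),\quad K=4\re(\nabla\bar u\otimes\nabla u),\quad P=2g(|u|)|u|^2-4G(u).
\]
All four are bounded in $L^\infty_tL^1_x$, and $P\ge g(|u|)|u|^2$ by \eqref{eq:FG}. In the sense of distributions,
\begin{equation}\label{eq:laws}
\partial_t\rho+\dv J=0,\qquad \partial_tJ+\dv\big(K-D^2\rho+P\,\mathrm{Id}\big)=0 .
\end{equation}
Since $\xi\cdot(\nabla\rho+iJ)=2\bar u\,\xi\cdot\nabla u$, we also have
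\begin{equation}\label{eq:CS}
(\xi\cdot J)^2+(\xi\cdot\nabla\rho)^2\le\rho\,K\xi\cdot\xi,\qquad\xi\in\R^3 .
\end{equation}

Our first ingredient is a pair of spacetime bounds. One of them needs the following theorem of Li \cite{Li}; see also \cite{CL}.

\begin{lem}[\cite{Li}]\label{lem:MA}
Let $\T=\R^3/\Lambda\Z^3$, and let $f\in C^\infty(\T)$ be positive with mean value one. There is a unique $\varphi\in C^\infty(\T)$ of mean zero such that $\mathrm{Id}+D^2\varphi>0$ and $\det(\mathrm{Id}+D^2\varphi)=f$.
\end{lem}

\begin{lem}[Spacetime bounds]\label{lem:ST}
The functions
\[
L_1(t)=\int g(|u|)|u|^{8/3}dx,\qquad
L_2(t)=\int\frac{g(|u|)|u|^2}{|x|}\,dx+\sum_{j\ge1}\frac{2^j}{j^2}\int_{|x|\le2^{-j}}|\nabla u|^2dx
\]
satisfy $\int_\R(L_1+L_2)\,dt\les1$.
\end{lem}

\begin{proof}
The bound for $L_2$ is classical \cite{LS}. The weight $w=(R^2+|x|^2)^{1/2}$ satisfies $|\nabla w|\le1$, $D^2w\ge R^2w^{-3}\,\mathrm{Id}$, $\Delta w\ge2/w$ and $\Delta^2w\le0$. Testing the second equation in \eqref{eq:laws} against $\nabla w$ gives, uniformly in $R>0$,
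\[
\frac1R\int_\R\int_{|x|\le R}|\nabla u|^2dx\,dt+\int_\R\int\frac Pw\,dx\,dt\les\sup_t\norm{J(t)}_1\les1 .
\]
Take $R=2^{-j}$ in the first term and let $R\to0$ in the second.

We turn to $L_1$. We may assume $m_0:=\norm u_2^2>0$. Convolve $\rho,J,K,P$ with a nonnegative mollifier in $(t,x)$, sum their translates by $\Lambda\Z^3$, and add the constant $m_0\Lambda^{-3}$ to $\rho$. We keep the same letters for the resulting functions. They are smooth on $\R\times\T$, and $\rho$ is positive with mean $\bar\rho=2m_0\Lambda^{-3}$. The equations \eqref{eq:laws} persist because they are linear, and \eqref{eq:CS} persists by the Cauchy--Schwarz inequality. The $L^1_x$ bounds for $J,K,P$ are unchanged. By \eqref{eq:CS},
\begin{equation}\label{eq:stress}
K-D^2\rho\ge\frac{J\otimes J}\rho-\rho\,D^2\log\rho .
\end{equation}

Let $\varphi(t)$ be given by Lemma \ref{lem:MA} with $f=\rho(t)/\bar\rho$, and set $H=\mathrm{Id}+D^2\varphi$, with inverse $(H^{ij})$. The matrix $\rho H^{-1}$ is $\bar\rho$ times the cofactor matrix of a Hessian. So, summing over repeated indices,
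\begin{equation}\label{eq:cof}
\partial_i(\rho H^{ij})=0 .
\end{equation}
The linearized operator is thus a multiple of $\dv(\rho H^{-1}\nabla\,\cdot\,)$, which is invertible between H\"older spaces of mean zero functions. By the implicit function theorem, $\varphi$ is smooth in $(t,x)$. Also $|\partial_k\varphi|\le\Lambda$ for each $k$, since $\varphi$ is periodic and $\partial_k^2\varphi>-1$. Hence
\[
V(t)=\int_\T\nabla\varphi\cdot J\,dx
\]
satisfies $|V|\les\Lambda$. By \eqref{eq:laws} and \eqref{eq:stress},
\begin{align*}
V'&=\int_\T\nabla\partial_t\varphi\cdot J+\int_\T H:(K-D^2\rho+P\,\mathrm{Id})-\int_\T(\tr K+3P)\\
&\ge I+II+\int_\T P\tr H-C,
\end{align*}
where
\[
I=\int_\T\nabla\partial_t\varphi\cdot J+\int_\T\frac{HJ\cdot J}\rho,\qquad
II=-\int_\T\rho\,H_{kl}\,\partial_k\partial_l\log\rho .
\]

For the term $I$, put $W=\rho H^{-1}\nabla\partial_t\varphi$. Differentiating $\bar\rho\det H=\rho$ in time gives $\dv W=\partial_t\rho=-\dv J$. Hence $\int_\T\rho^{-1}HW\cdot(J+W)=0$, and
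\[
I=\int_\T\rho^{-1}HJ\cdot(J+W)=\int_\T\rho^{-1}H(J+W)\cdot(J+W)\ge0 .
\]

For the term $II$, we differentiate $\log\rho=\log\bar\rho+\log\det H$ twice, as in the classical estimates for the Monge--Amp\`ere equation (compare \cite{Kol}). Since $\partial_k\partial_lH_{ij}=\partial_i\partial_jH_{kl}$, we get
\[
\partial_k\partial_l\log\rho=H^{ij}\partial_i\partial_jH_{kl}-\Gamma_{kl},\qquad
\Gamma_{kl}=\tr\big(H^{-1}\partial_kH\,H^{-1}\partial_lH\big).
\]
Here $\Gamma$ is the Gram matrix of the symmetric matrices $H^{-1/2}(\partial_kH)H^{-1/2}$, so $H:\Gamma\ge0$. Integrating by parts and using \eqref{eq:cof},
\[
II=\int_\T\rho\,H:\Gamma+\int_\T\rho H^{ij}\,\partial_iH_{kl}\,\partial_jH_{kl}\ge0 .
\]

Finally, $\tr H\ge3(\det H)^{1/3}=3\Lambda(2m_0)^{-1/3}\rho^{1/3}$. Integrating $V'$ over $[-S,S]$ gives
\[
\int_{-S}^S\int_\T\rho^{1/3}P\,dx\,dt\les m_0^{1/3}(1+S/\Lambda).
\]
On $[-\Lambda/2,\Lambda/2]^3$ the periodized $\rho$ and $P$ dominate the mollified ones. Let $\Lambda\to\infty$, then $S\to\infty$, and then remove the mollifier by Fatou's lemma.
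\end{proof}

The second ingredient is a regularity criterion. Let $0<\gamma<1$ and $B\ge1$. We say that a time $s$ is \emph{$(\gamma,B)$-good for $L$} if
\begin{equation}\label{eq:good}
s\ge\frac1B\qquad\text{and}\qquad\int_{s-\tau}^{s+\tau}L(t)\,dt\le B\tau^\gamma\quad\text{for all }0<\tau\le1 .
\end{equation}
We will show that $u$ is bounded shortly after a good time. For general data this rests on two bounds for the nonlinearity in the same space. One holds across singularities, and the other is used to restart the solution.

\begin{lem}[Nonlinear estimates]\label{lem:nonlinear}
Let $4<p<p_*$ and $\gamma_p<\gamma<1$. There are $\eps\in(0,\frac1{10})$, $\sigma\in(0,\frac13)$, $b>1$ and $\kappa\in(0,\frac\eps p)$ with the following properties. Put
\[
\frac1q=\frac16+\frac\eps3,\qquad m=\frac{3p}{2(1-\eps)} .
\]
Then $p<q<6$, $B^\sigma_q\subset L^m$, $\frac{1-\gamma}b\le\eps+\kappa$, and
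\begin{align}
\norm{F(u(t))}_{B^\sigma_{q'}}&\les L_1(t)^{1/b},\label{eq:N1}\\
\norm{F(u(t))}_{B^{\sigma'}_{q'}}&\les\norm{u(t)}_m^p\norm{u(t)}_{B^{\sigma'}_q},\qquad0<\sigma'<1.\label{eq:N2}
\end{align}
\end{lem}

\begin{proof}
Let
\[
\eps_p=\frac{24+74p-15p^2}{30p^2+80p+24}.
\]
The numerator is positive because $p<p_*$. For $p>4$ it is less than $40(6-p)$, and the denominator exceeds $200p$. So $0<\eps_p<\frac{6-p}{5p}<\frac1{10}$. Take $0<\eps<\eps_p$. Then $p<q<6<m$. Define
\[
\sigma=\frac{22-3p-(6p+16)\eps}{9p+6}<\frac13,\qquad b=\frac{p+\frac83}{p+1-\sigma}.
\]
The value of $\sigma$ is chosen so that
\begin{equation}\label{eq:holder}
\frac1b+\frac\sigma2=\frac56-\frac\eps3=\frac1{q'} .
\end{equation}
The inequality $\eps<\eps_p$ is equivalent to
\begin{equation}\label{eq:sigma}
\sigma>\frac{p-4+(2p+4)\eps}{2p}=\frac3q-\frac3m .
\end{equation}
Thus $\sigma>0$, $b>1$, and $B^\sigma_q\subset L^m$ by \eqref{eq:emb}.

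At $\eps=\eps_p$ there is equality in \eqref{eq:sigma}, and \eqref{eq:holder} gives
\[
\frac1b=\frac{7p+12-(10p+12)\eps_p}{12p}=\frac{30p(p+1)}{30p^2+80p+24}.
\]
Therefore, as $\eps\to\eps_p$,
\[
b\Big(\eps+\frac\eps p\Big)\to\frac{24+74p-15p^2}{30p^2}=1-\gamma_p>1-\gamma .
\]
So we can fix $\eps$ near $\eps_p$, and then $\kappa$ near $\eps/p$, with $\frac{1-\gamma}b\le\eps+\kappa$.

Let $\tilde u=u(t,\cdot+y)$ and $h=\max(|u|,|\tilde u|)$. By \eqref{eq:FG},
\[
|F(u)-F(\tilde u)|\les g(h)|u-\tilde u|\les g(h)h^{1-\sigma}|u-\tilde u|^\sigma .
\]
The same holds with $\tilde u=0$. Since $\frac pm+\frac1q=\frac1{q'}$, the first bound gives \eqref{eq:N2}. Since $b>1$ and $g(h)\le h^p$, we have $(g(h)h^{1-\sigma})^b\le g(h)h^{8/3}$. By \eqref{eq:holder}, the second bound then gives
\[
\norm{F(u)-F(\tilde u)}_{q'}\les L_1(t)^{1/b}\norm{u-\tilde u}_2^\sigma ,
\]
and \eqref{eq:N1} follows from \eqref{eq:energy}.
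\end{proof}

\begin{prop}[Regularity criterion]\label{prop:gen}
Let $4<p<p_*$, $\gamma_p<\gamma<1$ and $B\ge1$. There are $T\in(0,\frac1{4B}]$ and $C$, depending only on $p,A,\gamma,B$, such that if $s$ is $(\gamma,B)$-good for $L_1$, then
\[
\norm{u(t)}_\infty\le C,\qquad s+T\le t\le s+4T .
\]
\end{prop}

\begin{proof}
We use the exponents of Lemma \ref{lem:nonlinear}. Note that $3(\frac12-\frac1q)=1-\eps$ and $\sigma<\frac2q$.

\emph{Step 1: the past.} Let $a=\max(0,s-1)$ and $s<t\le s+1$. Then $t\ge t-a\ge1/B$, so $\norm{U_a(t)}_{B^\sigma_q}\les1$ by \eqref{eq:past} and \eqref{eq:besov}. By H\"older's inequality and \eqref{eq:good},
\[
\int_{s-\tau}^sL_1^{1/b}dt'\les\tau^{1-(1-\gamma)/b}\le\tau^{1-\eps-\kappa},\qquad\tau\le1 .
\]
Using \eqref{eq:besov}, \eqref{eq:N1} and \eqref{eq:sum}, we obtain
\[
\norm{U_s(t)}_{B^\sigma_q}\les1+\int_a^s(t-t')^{\eps-1}L_1(t')^{1/b}dt'
\les1+\sum_{\tau\le1}(t-s+\tau)^{\eps-1}\tau^{1-\eps-\kappa}\les(t-s)^{-\kappa}.
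\]

\emph{Step 2: restarting at time $s$.} Let
\[
Y(t)=\sup_{s<t'\le t}(t'-s)^\kappa\norm{u(t')}_{B^\sigma_q}.
\]
Since $u\in C(\R;H^2)$, the function $Y$ is continuous and tends to zero as $t\to s$. We apply \eqref{eq:duhamel} from time $s$, together with \eqref{eq:N2} and $B^\sigma_q\subset L^m$. As $(p+1)\kappa<1$, this gives
\[
Y(t)\le C_1+C_1(t-s)^{\eps-p\kappa}Y(t)^{p+1},\qquad s<t\le s+1 .
\]
Because $\eps>p\kappa$, a continuity argument shows that $Y(s+4T)\le2C_1$ if $T\le\frac1{4B}$ is small enough. We fix such a $T$.

\emph{Step 3: boundedness.} Let $s_j=s+jT/3$. By Step 2, $\norm{u(t)}_m\les1$ on $[s_1,s+4T]$. Apply \eqref{eq:duhamel} from time $s_1$, with \eqref{eq:past}, \eqref{eq:besov} and \eqref{eq:N2}. On that interval the continuous function $y(t)=\norm{u(t)}_{B^{2/q}_q}$ then satisfies
\[
y(t)\les(t-s_1)^{-1/2}+\int_{s_1}^t(t-t')^{\eps-1}y(t')\,dt' .
\]
Iterate this inequality until the kernel is bounded, and apply Gronwall's lemma. The result is $y(t)\les(t-s_1)^{-1/2}$.

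Fix $m_1\in(3p,3q)$. By \eqref{eq:emb}, $\norm{u(t)}_{m_1}\les1$ on $[s_2,s+4T]$. Now \eqref{eq:duhamel} from time $s_2$, \eqref{eq:past} and \eqref{eq:lin1} give
\[
\norm{u(t)}_\infty\les(t-s_2)^{-1/2}+\int_{s_2}^t(t-t')^{-3p/m_1}dt'\les1,\qquad s+T\le t\le s+4T .\qedhere
\]
\end{proof}

We now treat radial solutions, with $p>4$ arbitrary. Let $1-\frac2p<\gamma<1$. Write $\gamma=1-2\alpha$, so that $0<\alpha<\frac1p$, and fix $\beta$ with
\[
\max\Big(\alpha,\frac1{2p}\Big)<\beta<\frac1p .
\]
Suppose that $u$ is radial and that $s$ is $(\gamma,B)$-good for $L_2$. Put
\[
v(t)=u(s+t),\qquad\cL(t)=1+L_2(s+t),\qquad\ell(R)=\log(e+1/R).
\]
By \eqref{eq:good}, \eqref{eq:energy} and the definition of $L_2$,
\begin{equation}\label{eq:radhyp}
\int_{-\tau}^\tau\cL\,dt\les\tau^{1-2\alpha}\quad(0<\tau\le1),\qquad
\int_0^R|v_r(t,r)|^2r^2dr\les R\,\ell(R)^2\cL(t)\quad(R>0).
\end{equation}
These bounds control $v$ only on average in time. The next lemma turns them into a pointwise bound that is better than the scale-invariant rate $r^{-2/p}$.

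\begin{lem}[Exterior bound]\label{lem:ext}
Under these assumptions,
\[
|v(t,r)|\les\omega(r):=\min(r^{-2\beta},r^{-1})\qquad\text{whenever }r\ge|t|^{1/2},\ r>0 .
\]
\end{lem}

\begin{proof}
The radial Sobolev inequality gives $|v(t,r)|\les r^{-1}$ for all $t$ and $r$. It therefore suffices to prove, for all sufficiently small $R$, that
\begin{equation}\label{eq:extgoal}
|v(t,r)|\le R^{-2\beta},\qquad|t|\le R^2,\quad r\ge R .
\end{equation}
Write $\ell=\ell(R)$ and $I=[-2R^2,R^2]$. By \eqref{eq:radhyp} and averaging, there are $t_1\in[-2R^2,-R^2]$ and $r_0\in[R/2,R]$ with
\begin{equation}\label{eq:choice}
\cL(t_1)\les R^{-4\alpha},\qquad
\int_I|v_r(t,r_0)|^2dt\les R^{-2}\ell^2\int_I\cL\,dt\les\ell^2R^{-4\alpha}.
\end{equation}

Reflect $v$ across $r_0$, that is, let $z(t,y)=v(t,r_0+|y|)$ for $y\in\R$. Then $z\in C(I;H^1(\R))\cap C^1(I;L^2(\R))$, and in $H^{-1}(\R)$
\begin{equation}\label{eq:z}
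i\partial_tz+\partial_y^2z=F(z)+\nu,\qquad
\nu(t)=2v_r(t,r_0)\,\delta_0-\frac{2v_r(t,r_0+|y|)}{r_0+|y|} .
\end{equation}
By \eqref{eq:radhyp}, $\int_{R'}^{2R'}|v_r|^2dr\les\ell^2\cL(t)/R'$ for every $R'\ge R/2$. Summing over dyadic shells bounds $\norm{\partial_yz}_{L^2_y}$. Each of the $O(\ell)$ shells between $r_0$ and $1$ contributes $O(\ell\cL^{1/2})$ to $\int|v_r|\,dr$, and $|v|\les1$ for $r\ge1$. Thus
\begin{equation}\label{eq:zbounds}
R^{1/2}\norm{\partial_yz(t)}_{L^2_y}\les\ell\,\cL(t)^{1/2},\qquad
Z(t):=\norm{z(t)}_{L^\infty_y}\les\ell^2\cL(t)^{1/2}.
\end{equation}
Let $\norm{\nu(t)}$ denote the total variation of $\nu(t)$. By Cauchy--Schwarz, $\norm{\nu(t)}\les|v_r(t,r_0)|+R^{-1/2}\norm{\partial_yz(t)}_{L^2_y}$. So \eqref{eq:choice} and \eqref{eq:zbounds} give
\begin{equation}\label{eq:nu}
\int_I\norm{\nu(t)}^2dt\les\ell^2R^{-4\alpha}.
\end{equation}

Let $\Pi$ be a smooth Fourier cutoff on $\R$ to frequencies $|\xi|\les R^{-2}$. The energy bound \eqref{eq:energy} gives $\norm{\partial_yz}_{L^2_y}\les R^{-1}$, so
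\[
\norm{(1-\Pi)z(t)}_{L^\infty_y}\les R\,\norm{\partial_yz(t)}_{L^2_y}\les1 .
\]
For $0<\tau\le3R^2$ we have
\[
\norm{\Pi e^{i\tau\partial_y^2}\nu}_{L^\infty_y}\les\min(R^{-2},\tau^{-1/2})\norm\nu,\qquad
\norm{\Pi e^{i\tau\partial_y^2}f}_{L^\infty_y}\les\norm f_{L^\infty_y}+R^{1/2}\norm{\partial_yf}_{L^2_y}.
\]
The second bound follows from $\int|e^{-i\tau\xi^2}-1||\hat f(\xi)|\,d\xi\les\tau^{1/4}\norm{\partial_yf}_{L^2_y}$. The function $\min(R^{-2},\tau^{-1/2})$ has norm $O(\ell^{1/2})$ in $L^2(0,1)$.

Now apply $\Pi$ to the Duhamel formula for \eqref{eq:z} from time $t_1$. Use the first bound and \eqref{eq:nu} for $\nu$. Use the second bound and \eqref{eq:zbounds} for $z(t_1)$ and $F(z)$. For $t_1\le t\le R^2$ we get
\[
Z(t)\les\ell^2R^{-2\alpha}+\int_{t_1}^tZ(t')^p\,\ell^2\cL(t')^{1/2}dt'
\les\ell^2R^{-2\alpha}\Big(1+R^2\sup_{[t_1,t]}Z^p\Big).
\]
Since $p\beta<1$, the last bracket is at most $2$ as long as $Z\le R^{-2\beta}$. Since $\alpha<\beta$, it follows for small $R$ that $Z(t)\le\frac12R^{-2\beta}$. The latter also holds at $t=t_1$, by \eqref{eq:choice} and \eqref{eq:zbounds}. As $Z$ is continuous, \eqref{eq:extgoal} follows.
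\end{proof}

\begin{prop}[Radial regularity criterion]\label{prop:rad}
Let $p>4$, $1-\frac2p<\gamma<1$ and $B\ge1$. There are $T\in(0,\frac1{4B}]$ and $C$, depending only on $p,A,\gamma,B$, such that if $u$ is radial and $s$ is $(\gamma,B)$-good for $L_2$, then
\[
\norm{u(t)}_\infty\le C,\qquad s+T\le t\le s+4T .
\]
\end{prop}

\begin{proof}
We keep the notation above. Fix $0<\eta<\min(1-p\beta,\,2\beta-2\alpha,\,\beta)$, and let
\[
k(t)=\ell(|t|)\cL(t)^{1/2}+|t|^{-\beta}.
\]
Since $\alpha<\beta<\frac12$, the bounds \eqref{eq:radhyp} imply
\begin{equation}\label{eq:k}
\int_{-\tau}^\tau k^2dt\les\tau^{1-2\beta}\quad(\tau\le1),\qquad
\int_R^{2R}r|v_r|\,dr\les R\,\ell(R)\cL(t)^{1/2}.
\end{equation}

Let $\chi$ be smooth, equal to one on $[0,1]$ and to zero on $[2,\infty)$. For $t'<0$ put
\[
F_{\rm in}(t')=\chi(r/|t'|^{1/2})F(v(t')),\qquad F_{\rm out}(t')=F(v(t'))-F_{\rm in}(t').
\]
Let $0<t\le\frac12$. We apply \eqref{eq:duhamel} from time $\max(0,s-1)$, and use \eqref{eq:past}, \eqref{eq:disp} and \eqref{eq:lin2}. This gives
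\begin{align*}
\norm{v(t)}_\infty&\les1+\int_{-1}^0\frac{\norm{F_{\rm in}(t')}_1}{(t-t')^{3/2}}\,dt'
+\int_{-1}^0\frac{N(F_{\rm out}(t'))}{(t-t')^{1/2}}\,dt'
+\int_0^t\frac{N(F(v(t')))}{(t-t')^{1/2}}\,dt'\\
&=:1+I+II+III .
\end{align*}

For the term $I$, let $\tau/2\le|t'|\le\tau\le1$. Splitting according to whether $|v|\le\tau^{-\beta}$, and using the first term of $L_2$ where it is not, we find
\[
\norm{F_{\rm in}(t')}_1\les\tau^{\frac32-(p+1)\beta}+\tau^{\frac12+\beta}\cL(t').
\]
The integral over these $t'$ is $\les\tau^{\frac52-(p+1)\beta}+\tau^{\frac32+\beta-2\alpha}\les\tau^{\frac32-\beta+\eta}$. By \eqref{eq:sum}, $I\les t^{-\beta+\eta}$.

For the term $II$, we use Lemma \ref{lem:ext}, \eqref{eq:k} and $2p\beta>1$ to get
\begin{equation}\label{eq:out}
N(F_{\rm out}(t'))\les|t'|^{\frac12-(p+1)\beta}+\sum_{2R\ge|t'|^{1/2}}\omega(R)^pR\,\ell(R)\cL(t')^{1/2}
\les|t'|^{\frac12-p\beta}k(t').
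\end{equation}
The first term in the middle arises when the derivative falls on $\chi$. By \eqref{eq:k}, for $\tau\le1$,
\begin{equation}\label{eq:block}
\int_{\tau/2\le|t'|\le\tau}|t'|^{\frac12-p\beta}k(t')\,dt'\les\tau^{\frac32-(p+1)\beta}\le\tau^{\frac12-\beta+\eta}.
\end{equation}
By \eqref{eq:sum}, $II\les t^{-\beta+\eta}$.

For the term $III$, we make the bootstrap assumption
\begin{equation}\label{eq:boot}
\norm{v(t')}_\infty\le t'^{-\beta},\qquad0<t'\le t .
\end{equation}
It holds for small $t$, because $v\in C(\R;L^\infty)$. By \eqref{eq:boot} and \eqref{eq:k}, the region $r\le t'^{1/2}$ contributes $O(t'^{\frac12-p\beta}k(t'))$ to $N(F(v(t')))$. The region $r\ge t'^{1/2}$ is estimated as in \eqref{eq:out}. We also have a second bound, from \eqref{eq:energy} and $|v|\les\min(t'^{-\beta},r^{-1})$. The two bounds are
\[
N(F(v(t')))\les t'^{\frac12-p\beta}k(t'),\qquad N(F(v(t')))\les t'^{-p\beta}.
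\]
On $(0,t/2)$ use the first with \eqref{eq:block}. On $(t/2,t-t^2)$ use the first with Cauchy--Schwarz and \eqref{eq:k}. On $(t-t^2,t)$ use the second. We obtain
\[
III\les t^{-\beta+\eta}+\ell(t)^{1/2}\,t^{1-(p+1)\beta}+t^{1-p\beta}\les t^{-\beta+\eta}.
\]

Thus \eqref{eq:boot} implies $\norm{v(t)}_\infty\le C_1t^{-\beta+\eta}$. Choose $T\le\frac1{8B}$ with $C_1(4T)^\eta\le\frac12$. By continuity, \eqref{eq:boot} holds up to $t=4T$, which proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{Th1}.}\label{sub:proof}

The solutions $u_n$ of \eqref{eq:NLSn} satisfy all the estimates above with one value of $A$. By \eqref{eq:energy} they are bounded in $L^\infty_tH^1$, and $\partial_tu_n$ is bounded in $L^\infty_tH^{-2}$. So limit solutions exist, by the Arzel\`a--Ascoli theorem. From now on $u$ is a limit solution, and we pass to the corresponding subsequence.

For each $t$ we have $u_n(t)\to u(t)$ in $L^2_{\rm loc}$. The functions $g_n(|u_n(t)|)u_n(t)$ are bounded in $L^{(p+2)/(p+1)}$, so they converge weakly to $F(u(t))$, where now $F(u)=|u|^pu$. Hence $u$ satisfies \eqref{eq:duhamel} in $H^{-2}$. By Fatou's lemma, \eqref{eq:energy} and Lemma \ref{lem:ST},
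\begin{equation}\label{eq:limit}
\sup_t\big(\norm{u(t)}_{H^1}+\norm{F(u(t))}_1\big)+\int_\R\int|u|^{p+8/3}dx\,dt\les1 .
\end{equation}
By the symmetry $u(t)\to\overline{u(-t)}$, it is enough to consider positive times.

\emph{The criterion in the limit.} In case (1), fix $\gamma\in(\gamma_p,1)$ and let $L^n$ be the function $L_1$ of $u_n$. In case (2), fix $\gamma\in(1-\frac2p,1)$ and let $L^n$ be the function $L_2$ of $u_n$. By Lemma \ref{lem:ST}, along a further subsequence the measures $\mu_n=L^n\,dt$ converge vaguely to a finite measure $\mu$ on $\R$.

Let $B_0\ge1$ and $B=100B_0$. Let $T$ and $C$ be given by Proposition \ref{prop:gen} in case (1) and by Proposition \ref{prop:rad} in case (2). We claim that if
\begin{equation}\label{eq:density}
t_*\ge\frac1{B_0}\qquad\text{and}\qquad\mu([t_*-\tau,t_*+\tau])\le B_0\tau^\gamma\quad\text{for }T\le\tau\le4,
\end{equation}
then
\begin{equation}\label{eq:claim}
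\norm{u(t)}_\infty\le C\qquad\text{for }|t-t_*|\le T .
\end{equation}

To see this, recall that $\limsup\mu_n(I)\le\mu(I)$ for compact intervals $I$. Apply this to the finitely many radii $2^jT\le4$, $j\ge0$. For all large $n$ we get
\begin{equation}\label{eq:mun}
\mu_n([t_*-\tau,t_*+\tau])\le4B_0\tau^\gamma,\qquad T\le\tau\le2 .
\end{equation}
In particular $f=L^n\mathbf 1_{[t_*-4T,t_*]}$ has integral at most $16B_0T^\gamma$. The centered Hardy--Littlewood maximal function satisfies $|\{Mf>\lambda\}|\le3\lambda^{-1}\int f$. So there is $s_n\in[t_*-3T,t_*-2T]$ with $Mf(s_n)\le50B_0T^{\gamma-1}$.

The time $s_n$ is $(\gamma,B)$-good for $L^n$. Indeed, $s_n\ge1/B$. For $\tau\le T$, the inequality in \eqref{eq:good} follows from the bound on $Mf(s_n)$. For $T\le\tau\le1$ it follows from \eqref{eq:mun} with radius $\tau+3T\le\min(4\tau,2)$. Since $[t_*-T,t_*+T]\subset[s_n+T,s_n+4T]$, the proposition gives \eqref{eq:claim} for $u_n$. The bound passes to the weak limit.

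\emph{The size of $\Sigma$.} Suppose that $t_*>0$ and
\[
\limsup_{\tau\to0}\tau^{-\gamma}\mu([t_*-\tau,t_*+\tau])<\infty .
\]
Then \eqref{eq:density} holds for some $B_0$, so $t_*\notin\Sigma$. Since $\mu$ is finite, the Vitali covering lemma shows that the set where this upper limit is infinite has zero $\gamma$-dimensional Hausdorff measure. Hence $\dim_H\Sigma\le\gamma$. Letting $\gamma$ decrease proves \eqref{eq:dim1} and \eqref{eq:dim2}.

Now take $B_0=1$. For all large $t_*$ we have $\mu([t_*-4,t_*+4])\le T^\gamma$, and so \eqref{eq:density} holds. Therefore $\Sigma$ is compact, and there is $t_1\ge1$ such that
\begin{equation}\label{eq:late}
X(t):=\norm{u(t)}_\infty\les1,\qquad t\ge t_1 .
\end{equation}

\emph{The regular set.} Let $I$ be a compact interval in $(0,\infty)\setminus\Sigma$. Then $u$ is bounded for $t$ in a neighbourhood of $I$. So $F(u)\in L^\infty(I;H^1)$, and $u\in C(I;H^1)$ by \eqref{eq:duhamel}. On $I$ the function $u$ also solves a subcritical equation, obtained by changing $F$ outside the range of $u$. The standard $H^1$ theory \cite{Kato,Caz} then shows that $E(u(t))$ is constant on $I$.

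By \eqref{eq:lin1} with $m=4p$, for $t\in I$ and small $\delta>0$,
\begin{equation}\label{eq:split}
u(t)=e^{it\Delta}u_0-i\int_0^{t-\delta}e^{i(t-t')\Delta}F(u(t'))\,dt'+O_{L^\infty}(\delta^{1/4}).
\end{equation}
The first two terms are continuous in $(t,x)$, by the explicit formula for the kernel and dominated convergence. So $u$ is continuous on $I\times\R^3$. In case (2), $u$ is weakly continuous with values in radial $H^1$. This space embeds compactly into the continuous functions on each closed annulus, so $u$ is continuous on $\{x\ne0\}$.

\emph{Decay and scattering.} This last step follows Lin and Strauss \cite{LS}. By \eqref{eq:late}, the expansion \eqref{eq:split} holds uniformly for $t\ge t_1+1$ and $\delta\le1$. Thus
\[
X(t)\les t^{-3/2}+\int_0^{t-\delta}(t-t')^{-3/2}\norm{F(u(t'))}_1\,dt'+\delta^{1/4}.
\]
By \eqref{eq:limit} and H\"older's inequality, $\norm{F(u(t))}_1$ belongs to $L^\theta(\R)$ with $\theta=\frac{p+2/3}{p-1}\in(1,\infty)$. So the integral tends to zero as $t\to\infty$, for each $\delta$. It follows that $X(t)\to0$.

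Let $Q(\tau)=\min(|\tau|^{-3/4},|\tau|^{-3/2})$. By \eqref{eq:disp}, \eqref{eq:lin1} and \eqref{eq:late},
\begin{equation}\label{eq:Q}
\norm{e^{i\tau\Delta}F(u(t'))}_\infty\les Q(\tau)X(t')^{p-1},\qquad t'\ge t_1 .
\end{equation}
For $t_2\ge t_1$ and $t\ge2t_2$, the Duhamel formula therefore gives
\[
X(t)\les t_2\,t^{-3/2}+\sup_{[t_2,\infty)}X^{p-2}\int_{t_2}^tQ(t-t')X(t')\,dt' .
\]
Since $\int_1^tQ(t-t')t'^{-3/2}dt'\les t^{-3/2}$, the finite quantity $X_*(t)=\sup_{t_2\le t'\le t}t'^{3/2}X(t')$ satisfies
\[
X_*(t)\les t_2^{3/2}+X_*(t)\sup_{[t_2,\infty)}X^{p-2}.
\]
For large $t_2$ the last term can be absorbed. This proves the first bound in \eqref{eq:decay}.

Finally, $\norm{F(u(t))}_{H^1}\les X(t)^p$ is integrable on $[t_2,\infty)$. So $e^{-it\Delta}u(t)$ converges in $H^1$ to some $\phi_+$, and by \eqref{eq:Q},
\[
\norm{u(t)-e^{it\Delta}\phi_+}_\infty\les\int_t^\infty Q(t-t')X(t')^{p-1}dt'\le Ct^{-3(p-1)/2},\qquad t\ge t_2 .
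\]
This finishes the proof of Theorem \ref{Th1}. \qed

\begin{remark}
In the proof that $\Sigma$ is compact and satisfies \eqref{eq:dim1} or \eqref{eq:dim2}, the hypothesis $u_0\in L^1$ enters only through the first term of \eqref{eq:past}, at times $t\ge1/B$. These conclusions therefore hold for all $u_0\in H^1\cap L^{p+2}$ such that $\sup_{|t|\ge\delta}\norm{e^{it\Delta}u_0}_\infty<\infty$ for every $\delta>0$. This includes every $u_0\in H^2$.
\end{remark}

\end{document}
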